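\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{On the Convergence of Entropic Martingale Optimal Transport\\ to a Multidimensional Dupire Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

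\begin{abstract}
We identify the continuous-time limit of entropic martingale optimal transport in every dimension. Take a curve of positive densities on $\R^d$ that increases in convex order, and join the marginals at consecutive dates of a partition by their entropic martingale coupling. Under regularity, irreducibility and tail assumptions, these martingales converge in law, as the mesh tends to zero, to a Markov diffusion that depends only on the marginals. Its covariance is the inverse Hessian of a convex function, which solves a weighted form of Abreu's equation from K\"ahler geometry. For $d=1$ this is Dupire's formula. For $d\ge2$, where many diffusions share the same marginals, it singles out a canonical one. The main step is to solve this fourth-order equation on $\R^d$ with interior regularity. We do so through two maximum principles and an oscillation estimate for a coupled pair of Monge--Amp\`ere equations.
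\end{abstract}

\section{Introduction}

Martingales with prescribed marginals are basic objects of mathematical finance, where the marginals are inferred from option prices. For two marginals, their existence is characterized by Strassen's theorem \cite{St65}. For a curve of marginals $(\mu_t)$ on the real line, much more is known. Kellerer \cite{Ke72} proved that the martingale can be chosen Markov. Lowther \cite{Lo08} proved that, for weakly continuous marginals with connected supports, exactly one choice is continuous and strong Markov. For smooth densities, its volatility is given by Dupire's formula \cite{Du94}. In dimension $d\ge2$ this picture breaks down. The Fokker--Planck equation
\begin{equation}\label{eq:FP}
\partial_t\rho=\tfrac12\sum_{i,j}\partial_{ij}(\rho\,a^{ij})
\end{equation}
is a single equation for the $d(d+1)/2$ entries of the covariance $a$. Pammer, Robinson and Schachermayer \cite{PRS} showed that both the existence and the uniqueness of a Markov martingale can fail in higher dimensions.

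Between two marginals, however, entropy selects a martingale coupling in any dimension. Bifronte, Ley and Sylvestre \cite{BLS} recently proved that an explicit iteration computes it at a linear rate, for irreducible, non-degenerate and compactly supported marginals. A model with many maturities is obtained by chaining such couplings. We ask whether these models have a limit as the maturities become dense, and hence whether entropy yields a Dupire formula in $\R^d$.

\paragraph{Entropic Martingale Optimal Transport}Let $\MT(\mu,\nu)$ be the set of martingale couplings of $\mu$ and $\nu$, and let $H$ be the relative entropy. Given a cost $c$ and $\eps>0$, the problem is
\begin{equation}\label{eq:EMOT}\tag{EMOT}
\inf_{m\in\MT(\mu,\nu)}\int c\dd m+\eps H(m\mid\mu\otimes\nu).
\end{equation}
For $c=0$ its optimizer is the martingale Schr\"odinger bridge \cite{NuWi,BBBL}. When dual potentials exist, the optimizer has a density of the form $\exp\big((\ph(x)+\psi(y)+\zeta(x)\cdot(y-x)-c(x,y))/\eps\big)$.

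\paragraph{The Limit Equation and Main Result}
Take $(\mu,\nu)=(\mu_t,\mu_{t+h})$ and suppose, formally, that $\psi/\eps\approx-u/h$ with $u$ convex. By Laplace's method, the conditional law of $y$ is then close to a Gaussian with mean $x$ and covariance $h\,(D^2u(x))^{-1}$. Inserting this covariance in \eqref{eq:FP} gives one equation for one unknown:
\begin{equation}\label{eq:AD}\tag{AD}
\partial_t\rho=\tfrac12\sum_{i,j}\partial_{ij}(\rho\,u^{ij}),\qquad (u^{ij}):=(D^2u)^{-1}.
\end{equation}
For $d=1$ this is Dupire's equation. In general it is a weighted version of Abreu's equation \cite{Ab98}, which prescribes the scalar curvature of a toric K\"ahler metric.

Theorem~\ref{thm:main} makes this rigorous. For $C^1$ positive densities whose tails spread at a controlled speed, \eqref{eq:AD} is solvable if and only if the marginals increase strictly in convex order, in an infinitesimal sense. The solution is unique up to affine functions and is locally $C^{2,\beta}$. The chained optimizers of \eqref{eq:EMOT} converge in law to the diffusion
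\[
\mathrm dX_t=\big(D^2u_t(X_t)\big)^{-1/2}\dd B_t,\qquad X_t\sim\mu_t,
\]
along every sequence of partitions with vanishing mesh, for every bounded continuous $c$ and every fixed $\eps$.

\paragraph{Difficulties and Strategy of the Proof}
There are three obstacles.
\begin{enumerate}
\item The limiting entropy is $-\frac12\int\log\det a\dd\mu_t$, which is sublinear in $a$. By itself it excludes neither jumps nor concentration of the variance. Moreover, a merely measurable $a$ need not determine the law of a diffusion.
\item Equation \eqref{eq:AD} is of fourth order and is posed on the whole space. Its local regularity theory requires bounds on $\det D^2u$ and strict convexity, and neither is known beforehand.
\item No bounds on the potentials of \eqref{eq:EMOT} are available as $h\to0$. Any competitor must also match both marginals exactly.
\end{enumerate}

We solve \eqref{eq:AD} through an auxiliary second-order system. We look for convex functions $v_0,v_1$ whose gradients send the same density $e^{-W}$, with $W=(v_1-v_0)/s$, to truncations of two marginals at time distance $s$. Comparing the motion of the marginals with dilations bounds $W$ from above, and comparing it with translations bounds $W$ from below. An abstract oscillation estimate then gives H\"older continuity of $W$ as $s\to0$, and Caffarelli's theory applies.

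The solution $u$ is then used twice. We build a nearly Gaussian kernel with covariance slightly below $h(D^2u)^{-1}$, whose output is dominated by $\mu_{t+h}$ in convex order. Strassen's theorem completes it to a competitor without increasing the entropy. Next, $u$ serves as a test function for the matching lower bound, which forces the optimizer to be nearly Gaussian. Dual attainment for \eqref{eq:EMOT} is never needed.

\paragraph{Comparison with the Literature}
The works \cite{NuWi,CMS,BBBL} on the structure of \eqref{eq:EMOT}, and \cite{CCRW,KRW,BLS} on its computation, concern a fixed pair of marginals. On the line, chaining stretched Brownian motions approximates Dupire's model \cite{BBHK}; there the marginals already determine the limiting diffusion. In $\R^d$, the closest result is that of \cite{PRS}, which constructs a Markov diffusion after a Gaussian regularization of an arbitrary weakly continuous, square-integrable curve increasing in convex order. It needs no tail assumption, but it does not select a diffusion. Limits of entropic schemes leading to functionals of specific entropy type \cite{Ga91} appear in \cite{BCL,BDRZ}, with constraints at finitely many dates. As far as we know, the convergence of chained entropic martingale couplings along a full curve of marginals in dimension $d\ge2$, and its link with Abreu's equation, are new.

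On Delzant polytopes, Donaldson \cite{Do02,Do05} conjectured that Abreu's equation is solvable exactly when a linear functional is positive on non-affine convex functions. Our irreducibility assumption is the counterpart of this stability condition, and the duality argument of Section~\ref{sec:equation} follows his variational approach. The constant scalar curvature problem was solved for $d=2$ in \cite{Do09}, and under uniform stability in all dimensions by Chen and Cheng \cite{CC21}. See also \cite{CHLS} for interior estimates and \cite{FS11} for the periodic case. Our convergence result is analogous to the convergence of balanced metrics \cite{Do01}. These results concern compact spaces and do not apply to \eqref{eq:AD}.

Several tools are adapted from earlier work. Determinant bounds in Legendre variables are used in \cite{CHLS}, and Alexandrov-type arguments in \cite{CC21}. Our auxiliary system resembles the coupled K\"ahler--Einstein equations \cite{HW19}, and we solve it by Santambrogio's method \cite{Sa16} for moment measures \cite{CK15}. The oscillation estimate is a finite-difference version of the theorem of Caffarelli and Guti\'errez \cite{CG97}, proved with Moser's logarithmic estimate and a sliding argument as in \cite{Sav10}.

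\paragraph{Outline}
Section~\ref{sec:setting} gives the assumptions and the main theorem. Section~\ref{sec:marginals} derives comparison and coercivity estimates for the marginals. Section~\ref{sec:solve} solves \eqref{eq:AD}, and Section~\ref{sec:conv} proves convergence. Section~\ref{sec:examples} contains examples and discusses the assumptions.

\section{Setting and Main Result}\label{sec:setting}

\subsection{Definition of the Problem and Assumptions}

Let $(\mu_t)_{t\in[0,T]}$ be centered probability measures on $\R^d$, increasing in the convex order $\le_c$. We assume that their second moments are finite and continuous at $t=0$. The measure $\mu_0$ may be singular, for instance a Dirac mass. For $t>0$, $\mu_t$ has a density $\rho_t=e^{-V_t}$. We write $\dot\rho_t=\partial_t\rho_t$ and
\[
g_t:=\partial_t\log\rho_t,\qquad q_t(x):=x\cdot\nabla V_t(x)-d,\qquad L_t(\ph):=\int\ph\,\dot\rho_t\dd x .
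\]
We also set $\|f\|_*:=\int(1+|x|^2)|f|\dd x$, $A:B:=\tr(AB)$ and $\Ent(\rho):=\int\rho\log\rho$. We identify a density with its measure, and $B_r$ is the centered ball of radius $r$.

\begin{assumption}\label{ass}\hfill
\begin{itemize}
\item \textbf{Regularity}: $V\in C^1((0,T]\times\R^d)$, and $t\mapsto\rho_t$ is $C^1$ on $(0,T]$ for the norm $\|\cdot\|_*$.
\item \textbf{Tails}: for every $t_*>0$ there are $\lambda\in(0,1]$ and $R_0>0$ such that
\begin{equation}\label{eq:tails}
\lambda\,(1+|\nabla V_t(x)|)\le g_t(x)\le\lambda^{-1}q_t(x)\qquad\text{for }t\in[t_*,T],\ |x|\ge R_0 .
\end{equation}
\item \textbf{Irreducibility}: $L_t(\ph)>0$ for all $t\in(0,T]$ and all non-affine Lipschitz convex $\ph$.
\end{itemize}
\end{assumption}

\begin{remark}
A translation with velocity $p$ has $g=p\cdot\nabla V$, and a dilation at unit rate has $g=q$. So \eqref{eq:tails} says that the tails spread faster than a slow translation and more slowly than a fast dilation. The lower bound plays the role of non-degeneracy in \cite{CMS,BLS}, which asks the convex hull of the support to expand.
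\end{remark}

By \eqref{eq:tails}, $\rho_t$ decreases along rays outside $B_{R_0}$, so it is bounded uniformly for $t\in[t_*,T]$. Hence $|\rho_t\log\rho_t|\le C(1+|x|^2)\rho_t+e^{-|x|^2}$, and $t\mapsto\Ent(\rho_t)$ is finite and continuous on $(0,T]$. Also $\dot\rho_t\ge\lambda\rho_t$ outside $B_{R_0}$, so $L_t(\ph)\in(-\infty,+\infty]$ is defined for every convex $\ph:\R^d\to\R$. It vanishes on affine functions. Let $\ph^{[r]}$ be the supremum of the affine minorants of $\ph$ that touch it in $\overline B_r$. This function is convex and Lipschitz, and it equals $\ph$ on $B_r$. Therefore
\begin{equation}\label{eq:trunc}
L_t(\ph^{[r]})\le L_t(\ph)\qquad\text{for }r\ge R_0 .
\end{equation}

Fix $\eps>0$ and a bounded continuous cost $c$. For $t<t'$ set
\[
\Hs(t,t'):=\inf_{m\in\MT(\mu_t,\mu_{t'})}H(m\mid\mu_t\otimes\mu_{t'}).
\]
We shall see that $\Hs(t,t')<\infty$. By weak compactness and strict convexity, \eqref{eq:EMOT} then has a unique optimizer for $(\mu_t,\mu_{t'})$. An \emph{entropic martingale} along a partition $0=t_0<\dots<t_\ell=T$ is a continuous martingale $M$ such that $(M_{t_k})_k$ is a Markov chain and each pair $(M_{t_k},M_{t_{k+1}})$ has this optimal law. The interpolation between dates is arbitrary; one may use the F\"ollmer martingales of \cite{BBBL}.

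\subsection{Definition of the Limit Equation and Uniqueness}\label{sec:equation}

A measurable field $b$ of positive semidefinite matrices is \emph{admissible at time $t$} if $\int\tr b\dd\mu_t<\infty$ and
\begin{equation}\label{eq:adm}
\tfrac12\int b:D^2\ph\dd\mu_t=L_t(\ph)\qquad\text{for all }\ph\in C_c^\infty(\R^d).
\end{equation}
A function $u\in C^2(\R^d)$ with $D^2u>0$ is a \emph{solution of \eqref{eq:AD} at time $t$} if $(D^2u)^{-1}$ is admissible and $L_t(u)\le d/2$. The last requirement is a condition at infinity: formally, $\ph=u$ in \eqref{eq:adm} gives $L_t(u)=d/2$. The next two statements do not use irreducibility.

\begin{lemma}\label{lem:duality}
Let $b$ be admissible. Then \eqref{eq:adm} holds for all smooth $\ph$ with bounded Hessian. Moreover,
\[
\tfrac12\int\rho_t\,b:D^2\ph\le L_t(\ph)
\]
for all convex $\ph\in C^2(\R^d)$. If $b$ is continuous, this holds for all convex $\ph:\R^d\to\R$, with $D^2\ph$ a measure.
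\end{lemma}

\begin{proof}
For the first claim, apply \eqref{eq:adm} to $\ph\,\chi(\cdot/r)$ for a cutoff $\chi$. The Hessians are bounded uniformly in $r\ge1$, so dominated convergence applies. For the second, let $r\ge R_0$ and let $\ph_k$ be mollifications of $\ph^{[r]}$. They are convex with bounded Hessian. If $\chi\in C_c(B_r)$ and $0\le\chi\le1$, then $\frac12\int\chi\rho_t\,b:D^2\ph_k\le L_t(\ph_k)$. Let $k\to\infty$, use \eqref{eq:trunc}, and let $\chi\uparrow1$.
\end{proof}

\begin{proposition}\label{prop:unique}
At each time, \eqref{eq:AD} has at most one solution up to affine functions. If it has one, then $L_t(\ph)>0$ for every non-affine convex $\ph$.
\end{proposition}

\begin{proof}
Let $a,\tilde a$ be the inverse Hessians of two solutions. Lemma~\ref{lem:duality} gives $\int(a:\tilde a^{-1}+\tilde a:a^{-1})\dd\mu_t\le2d$. The integrand is at least $2d$, with equality only where $a=\tilde a$. The second claim is Lemma~\ref{lem:duality} with $b=a$.
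\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let Assumption~\ref{ass} hold.
\begin{enumerate}[label=(\roman*)]
\item For each $t\in(0,T]$, \eqref{eq:AD} has a solution $u_t$, unique up to affine functions. The field $a_t(x):=(D^2u_t(x))^{-1}$ is continuous in $(t,x)$ and locally H\"older in $x$.
\item There is a continuous martingale $X$, unique in law, with $X_t\sim\mu_t$ for all $t\in[0,T]$ and $\mathrm d\langle X\rangle_t=a_t(X_t)\dd t$. It is Markov.
\item If $M^n$ are entropic martingales along partitions whose mesh tends to zero, then $M^n\to X$ in law on $C([0,T];\R^d)$.
\item For $t\in(0,T)$, as $h\downarrow0$,
\[
\Hs(t,t+h)=-\frac d2\log(2\pi eh)-\Ent(\rho_t)-\frac12\int\log\det a_t\dd\mu_t+o(1).
\]
\item Every continuous martingale $M$ with marginals $(\mu_t)$ and $\mathrm d\langle M\rangle_t=\Sigma_t\dd t$ satisfies $\E\log\det\Sigma_t\le\E\log\det a_t(X_t)$ for a.e.\ $t$. Equality holds for a.e.\ $t$ only if $M$ has the law of $X$.
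\end{enumerate}
\end{theorem}

By Proposition~\ref{prop:unique}, irreducibility is also necessary for (i).

\section{Properties of the Marginals}\label{sec:marginals}

Fix $t_*\in(0,T)$. Unless stated otherwise, constants depend on the curve $(\mu_t)$ and on $t_*$, but not on $t\in[t_*,T]$.

Let $t_*\le t<t+s\le T$ and $N\in[1/s,\infty]$. Condition $\rho_t$ on $B_N$ and $\rho_{t+s}$ on $B_{(1+s)N}$, and translate both densities so that they are centered. We obtain densities $\varrho_0,\varrho_1$, positive on open balls $\Omega_0,\Omega_1$. We call $(\varrho_0,\varrho_1)$ an \emph{$s$-pair at time $t$} if the following are all at most $s^2$ in size: the two translations, the logarithms of the two normalizing constants, $\|\varrho_0-\rho_t\|_*$ and $\|\varrho_1-\rho_{t+s}\|_*$. This holds for all large $N$. It includes $N=\infty$, where the pair is $(\rho_t,\rho_{t+s})$. We write
\[
f:=(\varrho_1-\varrho_0)/s .
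\]
For $s_n$-pairs at times $t_n\to t$ with $s_n\to0$, we have $f_n\to\dot\rho_t$ in $\|\cdot\|_*$. Also $\varrho^n_i\to\rho_t$ in $\|\cdot\|_*$ and locally uniformly.

\subsection{Pointwise Comparison of Nearby Marginals}

\begin{lemma}\label{lem:compare}
Set $\eta=\lambda/2$ and $K=2/\lambda$. There are $C_0,R>0$ such that, with $\omega:=\eta-C_0\mathbf 1_{B_R}$, every $s$-pair with $s\le\lambda/4$ satisfies, for all $x\in\R^d$ and $|p|\le\eta$,
\begin{align}
\varrho_1(x+sp)&\ge e^{s\omega(x)}\varrho_0(x),\label{eq:transl}\\
(1-Ks)^d\varrho_0\big((1-Ks)x+sp\big)&\ge e^{s\omega(x)}\varrho_1(x).\label{eq:dil}
\end{align}
In particular, $f\ge\omega\varrho_0$.
\end{lemma}

\begin{proof}
First let $N=\infty$ and $|p|\le\lambda$. For $0\le\tau\le s$,
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\log\rho_{t+\tau}(x+\tau p)&=g-p\cdot\nabla V,\\
\frac{\mathrm d}{\mathrm d\tau}\log\Big[(1-K\tau)^d\rho_{t+s-\tau}\big((1-K\tau)x+\tau p\big)\Big]&=-g+\frac{Kq-p\cdot\nabla V}{1-K\tau},
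\end{align*}
where the right-hand sides are evaluated along the respective paths. If $|x|\ge2R_0+2$, both paths avoid $B_{R_0}$. There $Kq\ge2g$ and $g-|p||\nabla V|\ge\lambda$, so both derivatives are at least $\lambda$. For the other $x$ they are bounded. This proves both inequalities with $\lambda$ in place of $\eta$.

For $N<\infty$, the translations change $p$ by at most $2s\le\eta$, and the normalizations change the exponent by at most $2s^2\le s\eta$. The supports cause no problem, since $N+s\le(1+s)N$ and $(1-Ks)(1+s)N+s\le N$. We may take $R=2R_0+3$. The last claim is \eqref{eq:transl} with $p=0$.
\end{proof}

\subsection{Coercivity on Convex Functions}

Let $\Ncal$ be the set of lower semicontinuous convex $\ph:\R^d\to[0,\infty]$ with $\ph(0)=0$. The compactness argument for (c) below is modeled on those of \cite{Do02,CMS,BLS}.

\begin{lemma}\label{lem:coercive}\hfill
\begin{enumerate}[label=(\alph*)]
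\item For each $r$ there is $C_r$ such that $\sup_{B_r}\ph\le C_r\int\ph\varrho_0$ for all $\ph\in\Ncal$ and all $s$-pairs with $s$ small enough, depending on $r$.
\item Consider $s_n$-pairs at times $t_n\to t$ with $s_n\to0$, and $\ph_n\in\Ncal$ with $\sup_n\int\ph_n\varrho_0^n<\infty$. Along a subsequence, $\ph_n$ converges locally uniformly to a finite $\ph\in\Ncal$, and $L_t(\ph)\le\liminf\int\ph_nf_n$.
\item There are $\delta>0$ and $s_0\in(0,\lambda/4]$ such that every $s$-pair with $s\le s_0$ satisfies
\[
\int\ph\varrho_1\ge(1+\delta s)\int\ph\varrho_0\qquad\text{for all }\ph\in\Ncal .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\ph(x)>A$, then $\ph>A$ on a half-space containing $x$. For small $s$, the $\varrho_0$-mass of half-spaces meeting $B_r$ is bounded below.

(b) Compactness follows from (a). Since $f_n\ge0$ outside $B_R$, for $r\ge R$ we have $\int\ph_nf_n\ge\int_{B_r}\ph_nf_n\to\int_{B_r}\ph\dot\rho_t$. Let $r\to\infty$.

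(c) By monotone convergence it suffices to treat Lipschitz $\ph$. If the claim fails, there are pairs as in (b) and $\ph_n\in\Ncal$ with $\int\ph_n\varrho_0^n=1$ and $\int\ph_nf_n\le1/n$. The limit satisfies $L_t(\ph)\le0$. By \eqref{eq:trunc} and irreducibility, every $\ph^{[r]}$ with $r\ge R_0$ is affine, so $\ph=0$. But then
\[
\int\ph_nf_n\ge\eta-C_0\int_{B_R}\ph_n\varrho_0^n\longrightarrow\eta>0,
\]
a contradiction.
\end{proof}

\section{Solvability of the Limit Equation}\label{sec:solve}

We use the following results on the Monge--Amp\`ere equation, due to Alexandrov and Caffarelli \cite{Ca90a,Ca90b,Ca92}; see also \cite{Fi17}. Determinants of non-smooth convex functions are understood as Monge--Amp\`ere measures, which converge weakly under locally uniform convergence.
\begin{enumerate}[label=(MA\arabic*),leftmargin=*]
\item If $v:\R^d\to\R$ is convex and $\det D^2v$ lies locally between positive constants, then $v$ is strictly convex and locally $C^{1,\beta}$. Indeed, a contact set that is not a point has no extreme point, so it contains a line, and this would force $\det D^2v=0$.
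\item If moreover $\det D^2v$ is locally $C^\beta$, then $v$ is locally $C^{2,\beta}$. The estimate depends only on local bounds for $v$ and $\log\det D^2v$, on the $C^\beta$ norm, and on the modulus of strict convexity.
\item Suppose $\nabla v$ pushes a density $\alpha$ to a density $\varrho$ that lies between positive constants on a bounded convex set and vanishes outside it. Suppose also that $\alpha$ lies locally between positive constants on $\R^d$. Then $\det D^2v=\alpha/\varrho(\nabla v)$ as measures.
\item Suppose $\Lambda^{-1}\le\det D^2v\le\Lambda$, and let $S=\{v<\ell+\tau\}$ be compactly contained in the domain, where $\ell$ is a tangent plane. Then $|S|\asymp\tau^{d/2}$. If $\tau=1$ and $B_1\subset S\subset B_d$, the distance from $\{v<\ell+1/2\}$ to $\partial S$ is bounded below. The constants depend only on $d$ and $\Lambda$.
\end{enumerate}

\subsection{An Oscillation Estimate for Differences of Convex Functions}

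\begin{lemma}\label{lem:osc}
Let $v_0,v_1$ be convex $C^2$ functions on an open convex set $O$, let $s>0$, and set $W=(v_1-v_0)/s$. Assume that on $O$
\[
|W|,\,|\nabla v_1|\le\Lambda,\qquad\Lambda^{-1}\le\det D^2v_i\le\Lambda,\qquad|\det D^2v_1-\det D^2v_0|\le\Lambda s(1+|\nabla W|).
\]
Let $\ell$ be a tangent plane of $v_1$ and $S_\tau=\{v_1<\ell+\tau\}$. There is $\kappa=\kappa(d,\Lambda)\in(0,1)$ such that, if $S_\tau\Subset O$ and $s\le\kappa\tau$, then
\[
\osc_{S_{\tau/16}}W\le(1-\kappa)\osc_{S_\tau}W+\tau/\kappa .
\]
\end{lemma}

\begin{proof}
Here $C$ depends only on $d$ and $\Lambda$. Let $\kappa\le1/(32\Lambda)$. We may assume that $o:=\osc_{S_\tau}W\ge\tau/\kappa$.

\emph{Normalization.} By John's lemma there is an affine map $P$ with $B_1\subset P^{-1}S_\tau\subset B_d$. As $S_\tau$ contains a ball of radius $\tau/(2\Lambda)$, the linear part of $P^{-1}$ has norm at most $C/\tau$. Put $w_i=(v_i-\ell)\circ P/\tau$ and $E_r=\{w_1<r\}$. Then $|w_1-w_0|\le1/32$. By (MA4), $C^{-1}\le\det D^2w_i\le C$, and there is a cutoff $0\le\chi\le1$ with $\chi=1$ on $E_{1/2}$ and $|\nabla\chi|\le C$, whose support $D\subset E_1$ is at distance at least $1/C$ from $\partial E_1$. By convexity, $|\nabla w_i|\le C$ on $D$.

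Let $Z:E_1\to[0,1]$ be either $(W\circ P-\inf_{S_\tau}W)/o$ or $(\sup_{S_\tau}W-W\circ P)/o$, chosen so that $Z\ge1/2$ on at least half of $E_{1/2}$. Set $\sigma=so/\tau\le1$. For a suitable ordering $\{j,k\}=\{0,1\}$, the function $w_k-w_j-\sigma Z$ is constant, and
\begin{equation}\label{eq:detdiff}
|\det D^2w_k-\det D^2w_j|\le C\sigma(\kappa+|\nabla Z|).
\end{equation}
It suffices to prove that $Z>\kappa$ on $E_{1/16}$.

\emph{The set where $Z$ is small has small measure.} Let $w_\theta=(1-\theta)w_0+\theta w_1$ and $A=\int_0^1\cof D^2w_\theta\dd\theta$. Cofactor matrices of Hessians are divergence free, so \eqref{eq:detdiff} reads $|\operatorname{div}(A\nabla Z)|\le C(\kappa+|\nabla Z|)$. We have
\[
\int_D\det(I+D^2w_\theta)=|(\mathrm{Id}+\nabla w_\theta)(D)|\le C,
\]
and expanding the determinant gives $\int_D(\tr A+\Delta w_1)\le C$. The cofactor is monotone on positive semidefinite matrices, so $A\ge\frac1d\cof D^2w_1\ge(C\Delta w_1)^{-1}I$.

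Put $G=\log(Z+\kappa)$ and $\mathcal I=\int\chi^2A\nabla G\cdot\nabla G$. The Cauchy--Schwarz inequality gives $\int\chi|\nabla G|\le C\sqrt{\mathcal I}$. Testing the equation with $\chi^2/(Z+\kappa)$ gives
\[
\mathcal I\le2\int\chi|A\nabla G\cdot\nabla\chi|+C\int\chi^2(1+|\nabla G|)\le C\sqrt{\mathcal I}+C .
\]
Hence $\int_{E_{1/2}}|\nabla G|\le C$. The convex set $E_{1/2}\subset B_d$ contains a ball of radius $1/2$, and $(\log\frac12-G)_+$ vanishes on half of it. The $L^1$ Poincar\'e inequality yields
\begin{equation}\label{eq:smallset}
|E_{1/2}\cap\{Z\le4\kappa\}|\le C\big/\log\tfrac1{10\kappa}.
\end{equation}

\emph{A small value forces a large set.} Suppose that $Z\le\kappa$ at a point of $E_{1/16}$, and set $\Psi=Z/(8\kappa)+w_j$. For $|p|\le1/(32d)$, the minimum of $\Psi(z)-p\cdot z$ over $\overline E_1$ is at most $1/4$. A minimizer therefore satisfies $Z/(8\kappa)+w_1\le5/16$, so it lies in $E_{1/2}\cap\{Z\le4\kappa\}$. At this point $\nabla\Psi=p$, $|\nabla Z|\le C\kappa$, $D^2\Psi\ge0$, and
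\[
D^2w_k=(1-8\kappa\sigma)D^2w_j+8\kappa\sigma D^2\Psi .
\]
The concavity of $\det^{1/d}$ and \eqref{eq:detdiff} give $\det D^2\Psi\le C$ there. The map $\nabla\Psi$ sends the set of these minimizers onto a ball of radius $1/(32d)$, so by the area formula this set has measure at least $1/C$. For small $\kappa$ this contradicts \eqref{eq:smallset}.
\end{proof}

\subsection{A Coupled Monge--Amp\`ere System}

\begin{proposition}\label{prop:coupled}
Consider an $s$-pair with $s\le s_0$ and $N<\infty$. There are convex $v_0,v_1\in C^2(\R^d)$ with $\min v_1=v_1(0)=0$, such that $\nabla v_i:\R^d\to\Omega_i$ are diffeomorphisms and
\begin{equation}\label{eq:system}
\varrho_i(\nabla v_i)\det D^2v_i=e^{-W}\quad(i=0,1),\qquad W:=\frac{v_1-v_0}s .
\end{equation}
Moreover, $v_i(z)=\sigma_i(z)+o(|z|)$ at infinity, where $\sigma_i$ is the support function of $\Omega_i$.
\end{proposition}

\begin{proof}
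In this proof constants may depend on the pair. For a probability measure $\alpha$ with finite first moment, let $T_i(\alpha)$ be the maximum of $\int x\cdot z$ over couplings of $\varrho_i$ and $\alpha$. By Kantorovich duality,
\[
T_i(\alpha)=\min_v\int v\dd\alpha+\int v^*\varrho_i,
\]
where $v$ ranges over convex functions with $v(0)=0$ and subgradients in $\overline\Omega_i$. Such functions have $v^*\ge0$. If $\int v^*\varrho_i\le A$, the half-space argument of Lemma~\ref{lem:coercive}(a) gives $v^*\le C_\theta A$ on $(1-\theta)\Omega_i$, for $\theta\in(0,1)$. Hence
\begin{equation}\label{eq:support}
(1-\theta)\sigma_i-C_\theta A\le v\le\sigma_i .
\end{equation}
We minimize the translation invariant functional $J(\alpha)=\Ent(\alpha)+(T_1(\alpha)-T_0(\alpha))/s$.

\emph{Coercivity.} Let $\alpha$ be centered. Then $\int v\dd\alpha\ge0$, so the optimal $v$ satisfies \eqref{eq:support} with $i=0$ and $A=T_0(\alpha)$. Integrating gives $\int|z|\dd\alpha\le CT_0(\alpha)$.

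Since $\overline\Omega_0\subset\Omega_1$, there is $\gamma>0$ with $\int\ph((1+\gamma)x)\varrho_0\le C\int\ph\varrho_1$ for all $\ph\in\Ncal$. By convexity and Lemma~\ref{lem:coercive}(c), for small $\theta>0$,
\[
\int\ph\big((1+\theta\gamma)x\big)\varrho_0\le\Big(\theta C+\frac{1-\theta}{1+\delta s}\Big)\int\ph\varrho_1\le\int\ph\varrho_1 .
\]
Both densities are centered, so the dilation of $\varrho_0$ by $1+\theta\gamma$ is dominated by $\varrho_1$ in convex order. Thus $T_1\ge(1+\theta\gamma)T_0$. Finally, $\Ent(\alpha)\ge-\theta'\int|z|\dd\alpha-C_{\theta'}$ for every $\theta'>0$. So a centered minimizing sequence has bounded first moments.

\emph{Existence.} On a set of measures with bounded first moments, the optimal $v$ satisfy \eqref{eq:support} with a common $A$. The functions $v-\sigma_i$ are then equi-Lipschitz, vanish at $0$ and are uniformly $o(|z|)$. Hence $T_i(\alpha)-\int\sigma_i\dd\alpha$ is weakly continuous on that set. Both $\Ent(\alpha)$ and $\int(\sigma_1-\sigma_0)\dd\alpha$ are lower semicontinuous there, the latter because $\sigma_1\ge\sigma_0$. So $J$ has a minimizer $\alpha$.

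\emph{Optimality.} We have $\alpha>0$ a.e. Otherwise, moving a fraction $\theta$ of the mass to a bounded part of $\{\alpha=0\}$ would change $J$ by $\theta\log\theta+O(\theta)$. By Brenier's theorem, the optimal functions $v_i$ are therefore unique, and $\nabla v_i$ pushes $\alpha$ to $\varrho_i$.

Let $\zeta$ be bounded and compactly supported with $\int\zeta\dd\alpha=0$, and let $v_i^\theta$ be optimal for $\alpha_\theta=(1+\theta\zeta)\alpha$. Then
\[
\theta\int v_i^\theta\zeta\dd\alpha\le T_i(\alpha_\theta)-T_i(\alpha)\le\theta\int v_i\zeta\dd\alpha .
\]
By compactness and uniqueness, $v_i^\theta\to v_i$ locally uniformly as $\theta\to0$. Differentiating $J(\alpha_\theta)$ shows that $\log\alpha+(v_1-v_0)/s$ is constant.

In particular, $\alpha$ is positive and locally Lipschitz. Now (MA3), (MA1) and (MA2) give $v_i\in C^2$ with $D^2v_i>0$. So $\nabla v_i$ is a diffeomorphism onto $\Omega_i$, the interior of the domain of $v_i^*$. A translation in $z$ and additive constants give \eqref{eq:system} and the normalization. The asymptotics follow from \eqref{eq:support}.
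\end{proof}

Since $N\ge1/s\ge4$, $K\ge2$ and $\eta\le1/2$, these asymptotics imply
\begin{equation}\label{eq:infinity}
W(z)-\eta|z|\to+\infty,\qquad W(z)-Kv_1(z)+\eta|z|\to-\infty\qquad\text{as }|z|\to\infty .
\end{equation}
Set $U:=v_1^*\in\Ncal$ and $v_\theta:=(1-\theta)v_0+\theta v_1$.

\begin{lemma}\label{lem:identities}
For every $\ph\in C^2(\R^d)$,
\begin{equation}\label{eq:weak}
\int\ph f=\int_0^1\!\!\int D^2\ph(\nabla v_\theta):D^2v_\theta\;e^{-W}\dd z\dd\theta .
\end{equation}
Moreover, $\int Uf\le d$ and $\int U\varrho_0\le d/\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:system},
\[
\int\ph f=\frac1s\int\big(\ph(\nabla v_1)-\ph(\nabla v_0)\big)e^{-W}=\int_0^1\!\!\int\nabla\ph(\nabla v_\theta)\cdot\nabla W\,e^{-W}\dd z\dd\theta .
\]
Integration by parts gives \eqref{eq:weak}. It is justified because $v_\theta$ is convex and Lipschitz and $e^{-W}$ decays exponentially. Next, $z=\nabla U(\nabla v_1(z))$, so convexity gives $U(\nabla v_1)-U(\nabla v_0)\le s\,z\cdot\nabla W$. Therefore $\int Uf\le\int z\cdot\nabla We^{-W}=d$. As $U$ is bounded on $\Omega_0$, the last bound follows from Lemma~\ref{lem:coercive}(c).
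\end{proof}

\subsection{Boundedness of the Potentials}

\begin{proposition}\label{prop:bounds}
There is $C$ such that, for all small $s$ and all $s$-pairs with $N<\infty$,
\[
-C-|z|\le W(z)\le Kv_1(z)+C\qquad\text{for all }z\in\R^d .
\]
\end{proposition}

\begin{proof}
For small $s$, both densities lie between positive constants on $B_{R+2}$. By Lemmas~\ref{lem:coercive}(a) and~\ref{lem:identities}, $U\le C$ on $B_{R+2}$. Thus $|\nabla U|\le C$ on $B_{R+1}$ and $v_1(z)\ge|z|-C$. Write $x=\nabla v_0(z)$ and $y=\nabla v_1(z)$, so that
\begin{equation}\label{eq:ratio}
\frac{\det D^2v_0(z)}{\det D^2v_1(z)}=\frac{\varrho_1(y)}{\varrho_0(x)} .
\end{equation}

\emph{Upper bound.} Let $\psi(z)=\eta\sqrt{1+|z|^2}$. By \eqref{eq:infinity}, $\Phi=W-Kv_1+\psi$ attains its maximum at some $z$. At this point
\[
x=(1-Ks)y+s\nabla\psi,\qquad D^2v_0\ge(1-Ks)D^2v_1+sD^2\psi .
\]
Minkowski's determinant inequality, \eqref{eq:ratio} and \eqref{eq:dil} give
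\[
1+s\Big(\frac{\det D^2\psi}{\det D^2v_1}\Big)^{1/d}\le\Big(\frac{\varrho_1(y)}{(1-Ks)^d\varrho_0(x)}\Big)^{1/d}\le e^{-s\omega(y)/d}.
\]
Since $\omega>0$ outside $B_R$, this forces $y\in B_R$ and $\det D^2\psi\le C\det D^2v_1$. By \eqref{eq:system}, $e^{-W(z)}\ge C^{-1}(1+|z|)^{-d-2}$. Hence
\[
\max\Phi\le C+(d+2)\log(1+|z|)-K|z|+\eta|z|\le C .
\]

\emph{Lower bound.} By \eqref{eq:infinity}, $W(z)-p\cdot z$ attains its minimum for each $|p|\le\eta$. Let $\Gamma$ be the compact set of all these minimizers. On $\Gamma$ we have $y=x+sp$ and $D^2v_1=D^2v_0+sD^2W$, with $D^2W\ge0$. Using \eqref{eq:transl} this time,
\[
1+s\Big(\frac{\det D^2W}{\det D^2v_0}\Big)^{1/d}\le\Big(\frac{\varrho_0(x)}{\varrho_1(y)}\Big)^{1/d}\le e^{-s\omega(x)/d}.
\]
So $x\in B_R$ and $\det D^2W\le C\det D^2v_0\le Ce^{-W}$ on $\Gamma$. The area formula yields
\[
|B_\eta|\le\int_\Gamma\det D^2W\le C\int_\Gamma e^{-W}.
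\]
On the other hand, \eqref{eq:weak} with $\ph=|x|^2$ gives $\int\Delta v_0\,e^{-W}\le\int|x|^2f\le C$. Hence some $z_*\in\Gamma$ has $\Delta v_0(z_*)\le C$. At this point $e^{-W}=\varrho_0(x)\det D^2v_0\le C$ and $|z_*|=|\nabla U(y)|\le C$. With the corresponding $p$, we conclude that
\[
W(z)\ge W(z_*)+p\cdot(z-z_*)\ge-C-|z| .\qedhere
\]
\end{proof}

\subsection{Proof of Solvability}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Fix $t\in(t_*,T]$. Take $s_n\to0$ and $s_n$-pairs at times $t-s_n$ with $N<\infty$. Let $v_i^n,W_n,U_n$ be the associated functions. All estimates below hold for large $n$, with constants independent of $t$.

\emph{Strict convexity.} By Lemmas~\ref{lem:coercive} and~\ref{lem:identities}, a subsequence of $U_n$ converges locally uniformly to a finite $U\in\Ncal$ with $L_t(U)\le d$. By \eqref{eq:system},
\[
\det D^2U_n=\varrho_1^n\,e^{F_n},\qquad F_n:=W_n\circ\nabla U_n .
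\]
Since $v_1^n(\nabla U_n(y))\le y\cdot\nabla U_n(y)$, Proposition~\ref{prop:bounds} shows that $F_n$ is locally bounded. Thus, for suitable constants $C_r$, $U$ belongs to the class $\mathcal K$ of convex functions on $\R^d$ such that
\[
0\le U\le C_r,\qquad C_r^{-1}\le\det D^2U\le C_r\qquad\text{on }B_r,\text{ for all }r .
\]
By (MA1), the elements of $\mathcal K$ are strictly convex and $C^1$. Consequently $\mathcal K$ is compact in $C^1_{\rm loc}$, its elements have a common local modulus of strict convexity, and $U_n\to U$ in $C^1_{\rm loc}$.

\emph{H\"older estimate.} Write $D_U(y_0,y)=U(y_0)-U(y)-\nabla U(y)\cdot(y_0-y)$. This quantity increases as $y$ moves away from $y_0$ along a ray. Given $r$, choose $\tau_0>0$ such that $D_{U'}(y_0,y)\ge4\tau_0$ whenever $U'\in\mathcal K$, $|y_0|\le r$ and $|y-y_0|=1$.

Fix $y_0\in B_r$, and let $S_\tau$ be the sections of $v_1^n$ at $\nabla U_n(y_0)$. Then $\nabla U_n(y)\in S_\tau$ if and only if $D_{U_n}(y_0,y)<\tau$. Hence $S_{3\tau_0}\subset\nabla U_n(B_{r+1})$. On this section $z$, $v_1^n$, $\nabla v_1^n$, $W_n$ and $v_0^n$ are bounded. It contains a neighborhood of $S_{2\tau_0}$ of fixed width, so by convexity $\nabla v_0^n$ is bounded on $S_{2\tau_0}$.

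For bounded $x,y$ we have $|\log\varrho_1^n(y)-\log\varrho_0^n(x)|\le C(s_n+|y-x|)$. By \eqref{eq:system}, the hypotheses of Lemma~\ref{lem:osc} therefore hold on $O=S_{2\tau_0}$. Iterating that lemma gives $\beta\in(0,1)$ such that $\osc_{S_\tau}W_n\le C(\tau+s_n)^\beta$ for $\tau\le\tau_0$. Since $D_{U_n}(y_0,y)\le C|y-y_0|$,
\[
|F_n(y)-F_n(y_0)|\le C(|y-y_0|+s_n)^\beta\qquad\text{for }y,y_0\in B_r .
\]
So a subsequence of $F_n$ converges locally uniformly to a locally H\"older function $F$, and $\det D^2U=\rho_te^F$. By (MA2), for every $r$,
\begin{equation}\label{eq:C2}
\|U\|_{C^{2,\beta}(B_r)}\le C,\qquad D^2U\ge C^{-1}I\ \text{ on }B_r,
\end{equation}
where $C$ and $\beta$ depend on $r$ but not on $t$.

\emph{The equation.} The map $\nabla U$ is a diffeomorphism onto an open set $\Omega^*$. Its inverse is $\nabla v$, where $v=U^*$. On $\Omega^*$ we have $v_1^n\to v$ locally uniformly, and Proposition~\ref{prop:bounds} gives the same for $v_0^n$. Hence $\nabla v^n_\theta\to\nabla v$ and $W_n=F_n\circ\nabla v_1^n\to F\circ\nabla v$ locally uniformly on $\Omega^*$, while $D^2v_\theta^n\to D^2v$ as measures.

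Let $\ph\in C_c^\infty(B_r)$. On $\overline B_{r+1}$ the map $\nabla v_\theta^n\circ\nabla U$ is within distance $1$ of the identity, so by Brouwer's theorem its image contains $B_r$. As $\nabla v_\theta^n$ is injective, the integrand in \eqref{eq:weak} is supported in the compact set $\nabla U(\overline B_{r+1})$. Passing to the limit and substituting $z=\nabla U(x)$, we get
\[
L_t(\ph)=\int_{\Omega^*}D^2\ph(\nabla v):D^2v\;e^{-F(\nabla v)}\dd z=\int(D^2U)^{-1}:D^2\ph\dd\mu_t .
\]
For $\ph=|x|^2$ the integrand in \eqref{eq:weak} is nonnegative, and the same limit gives $2\int\tr(D^2U)^{-1}\dd\mu_t\le L_t(|x|^2)$. So $u_t:=U/2$ solves \eqref{eq:AD}. By Proposition~\ref{prop:unique}, it is the only solution in $\Ncal$.

\emph{Continuity in time.} Let $t_k\to t$. By \eqref{eq:C2}, $(u_{t_k})$ is relatively compact in $C^2_{\rm loc}$, and its limit points have positive definite Hessians. Identity \eqref{eq:adm} passes to the limit. The trace bound and the inequality $L_{t_k}(u_{t_k})\le d/2$ pass to the limit by Fatou's lemma. Every limit point is thus a solution at time $t$, and equals $u_t$.
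\end{proof}

\section{Convergence of the Entropic Martingales}\label{sec:conv}

In the first two subsections we fix $t_n\to t\in(0,T]$ and $h_n\downarrow0$ with $t_n+h_n\le T$, and we choose $t_*<t$. We abbreviate $h=h_n$, $\mu^n=\mu_{t_n}$, $\nu^n=\mu_{t_n+h}$, $\Hs_n=\Hs(t_n,t_n+h)$, $u=u_t\in\Ncal$, $a=a_t$ and $f_n=(\rho_{t_n+h}-\rho_{t_n})/h$.

\subsection{A Nearly Gaussian Competitor}

\begin{proposition}\label{prop:upper}
We have $\log\det a\in L^1(\mu_t)$, and
\[
\limsup_{n\to\infty}\Big(\Hs_n+\frac d2\log(2\pi eh)\Big)\le-\Ent(\rho_t)-\frac12\int\log\det a\dd\mu_t .
\]
\end{proposition}

\begin{proof}
Fix $\theta\in(0,1/4)$. Let $\xi$ be a standard Gaussian vector conditioned on a centered ball, so large that $\Ent(\operatorname{Law}\xi)\le-\frac d2\log(2\pi e)+\theta$. It is bounded and centered, and its covariance is a multiple of the identity, at most $I$.

\emph{A noise scale for the tails.} Let $\rho$ be $\rho_{t_n}$ or $\rho_t$. For $j\ge0$, on each dyadic cube $Q$ of side $2^{-j}$, set $\rho^{(j)}=\inf_{3Q}\rho$. Then $\rho^{(j)}\uparrow\rho$. For large $j$, apply \eqref{eq:transl} with $s=2\sqrt d\,2^{-j}/\eta$ and with $\rho$ as the later marginal. It shows that $\rho^{(j)}$ dominates $e^{-C_0s}$ times a probability density. We can therefore define $X\sim\rho$ and an integer $J\ge0$ with
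\[
\mathbb P(X\in\mathrm dx,\ J\le j)=\rho^{(j)}(x)\dd x,\qquad\mathbb P(J>j)\le C2^{-j}.
\]
We claim that, for finite $\ph\in\Ncal$ and $\sigma\|\xi\|_\infty\le2^{-j-1}$,
\begin{equation}\label{eq:cubes}
\int\big(\E\ph(x+\sigma\xi)-\ph(x)\big)\rho^{(j)}(x)\dd x\le C_d\,4^j\sigma^2\int\ph\rho .
\end{equation}
Indeed, the integrand is nonnegative. On each cube we may thus replace $\mathbf 1_Q$ by a cutoff $\chi_Q\ge\mathbf 1_Q$, supported in $2Q$, with $|D^2\chi_Q|\le C_d4^j$. Move the convolution onto $\chi_Q$, use $|\E\chi_Q(\cdot-\sigma\xi)-\chi_Q|\le C_d4^j\sigma^2\mathbf 1_{3Q}$, and sum over $Q$. This proves \eqref{eq:cubes}.

Take $\rho=\rho_t$ and $\ph=u$, which is integrable because $L_t(u)<\infty$. Letting $\sigma\to0$ and summing over $j$ gives $\E[8^{-J}\Delta u(X)]<\infty$. Since $\E J<\infty$, we get $\log_+\Delta u\in L^1(\mu_t)$. Together with $\tr a\in L^1(\mu_t)$, this proves $\log\det a\in L^1(\mu_t)$.

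\emph{The kernel.} Fix $r>0$. Choose finitely many nonnegative $\chi_k\in C_c(\R^d)$ such that $\chi=\sum_k\chi_k$ satisfies $\mathbf 1_{B_r}\le\chi\le1$. Take their supports so small that there are constant matrices $b_k$ with
\[
(1-2\theta)a\le b_k\le(1-\theta)a\qquad\text{on }\operatorname{supp}\chi_k .
\]
Draw $(X,J)$ as above, with $X\sim\mu^n$. With probability $\chi_k(X)$ set $\Theta=b_k^{1/2}$. With the remaining probability set $\Theta=\gamma4^{-J}I$, where $\gamma\in(0,1)$ satisfies $2C_d\gamma^2/\delta<\theta$. Let $Y_n=X+\sqrt h\,\Theta\xi$, with $\xi$ independent.

\emph{Convex order.} We claim that $\operatorname{Law}(Y_n)\le_c\nu^n$ for large $n$. Both laws are centered. So if the claim fails, then along a subsequence there are Lipschitz $\ph_n\in\Ncal$ with
\[
h^{-1}\E[\ph_n(Y_n)-\ph_n(X)]>\int\ph_nf_n .
\]
By Lemma~\ref{lem:coercive}, we may normalize $\int\ph_nf_n=1$. Then $\int\ph_n\dd\mu^n\le1/\delta$, and we may assume that $\ph_n\to\ph$ locally uniformly with $L_t(\ph)\le1$.

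By \eqref{eq:cubes}, the case $\Theta=\gamma4^{-J}I$ contributes at most $2C_d\gamma^2/\delta$ to the left-hand side. For each $k$, the nonnegative functions
\[
h^{-1}\big(\E\ph_n(\cdot+\sqrt h\,b_k^{1/2}\xi)-\ph_n\big)
\]
converge in distributions, hence as measures, to a limit bounded by $\frac12b_k:D^2\ph$. By Lemma~\ref{lem:duality}, these cases contribute in the limit at most
\[
\frac{1-\theta}2\int\rho_t\,a:D^2\ph\le(1-\theta)L_t(\ph)\le1-\theta .
\]
The total is eventually less than $1$, a contradiction.

\emph{Entropy.} By Strassen's theorem, we can follow $X\mapsto Y_n$ by a martingale kernel that ends at $\nu^n$. By data processing, $\Hs_n$ is at most the mutual information between $(X,\Theta)$ and $Y_n$. That is,
\[
\Hs_n\le\Ent(\operatorname{Law}\xi)-\frac d2\log h-\E\log\det\Theta-\Ent(\operatorname{Law}Y_n).
\]
The laws of $Y_n$ converge weakly to $\mu_t$ with bounded second moments, so $\liminf\Ent(\operatorname{Law}Y_n)\ge\Ent(\rho_t)$. Since $\E J^2\le C$, the Cauchy--Schwarz inequality gives
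\[
\liminf_n\E\log\det\Theta\ge\frac12\int\chi\log\det\big((1-2\theta)a\big)\dd\mu_t-C_\gamma\,\mu_t(B_r^c)^{1/2}.
\]
The choice of $\gamma$ does not depend on $r$. Let $r\to\infty$ and then $\theta\to0$.
\end{proof}

In particular, $\Hs(t',t'')<\infty$ for all $0\le t'<t''\le T$. To see this, use a short step of finite entropy inside $(t',t'')$, complete it on both sides by martingale kernels, and apply data processing.

\subsection{The One-Step Limit}

Let $\Gamma_t$ be the law of $(x,a_t(x)^{1/2}G)$, where $x\sim\mu_t$ and $G$ is an independent standard Gaussian. For signed measures in the variables $(x,\xi)$, we use the norm $\|\Gamma\|_{\rm w}=\int(1+|\xi|^2)\dd|\Gamma|$. By Lemma~\ref{lem:duality}, $\int|\xi|^2\dd\Gamma_t=L_t(|x|^2)$. Since $a$ is continuous, Scheff\'e's lemma shows that $t\mapsto\Gamma_t$ is continuous for this norm.

\begin{proposition}\label{prop:onestep}
Let $m^n$ be the optimizer of \eqref{eq:EMOT} for $(\mu^n,\nu^n)$, and let $\widehat m^n$ be its image under $(x,y)\mapsto(x,(y-x)/\sqrt h)$. Then $\|\widehat m^n-\Gamma_t\|_{\rm w}\to0$. Moreover, the $\limsup$ in Proposition~\ref{prop:upper} is a limit, and equality holds.
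\end{proposition}

\begin{proof}
Every $m\in\MT(\mu^n,\nu^n)$ satisfies
\begin{equation}\label{eq:second}
\frac1h\int|y-x|^2\dd m=\int|x|^2f_n\longrightarrow L_t(|x|^2).
\end{equation}
Hence $\int c\dd m\to\int c(x,x)\dd\mu_t$ along any sequence of such couplings. It follows that $H(m^n\mid\mu^n\otimes\nu^n)=\Hs_n+o(1)$. Let $m_x^n$ be the conditional laws, and set $e_n(x)=\Ent(m^n_x)+\frac d2\log(2\pi eh)$. Then
\begin{equation}\label{eq:en}
\int e_n\dd\mu^n=\Hs_n+\frac d2\log(2\pi eh)+\Ent(\rho_t)+o(1).
\end{equation}

Fix $r\ge R_0$ and put $\hat u=u^{[2r]}$. For $x\in B_r$, let $k^n_x$ be the probability density proportional to
\[
\exp\Big(-\frac{\hat u(y)-u(x)-\nabla u(x)\cdot(y-x)}h\Big).
\]
The numerator is at least $C_r^{-1}\min\{|y-x|^2,|y-x|\}$. By Laplace's method, uniformly in $x\in B_r$, the normalizing constant is $(2\pi h)^{d/2}(\det a(x))^{1/2}(1+o(1))$, and the total variation distance from $k_x^n$ to the Gaussian $N(x,ha(x))$ tends to zero. Since $m_x^n$ has mean $x$,
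\[
H(m^n_x\mid k^n_x)=e_n(x)-\frac d2+\frac1h\Big(\int\hat u\dd m_x^n-\hat u(x)\Big)+\frac12\log\det a(x)+o(1).
\]
The third term is nonnegative for all $x\in\R^d$. Its $\mu^n$-integral is $\int\hat uf_n\to L_t(\hat u)\le d/2$.

Outside $B_r$, we use that Gaussians minimize $\Ent$ for a given variance. With Jensen's inequality and \eqref{eq:second}, this gives $\int_{B_r^c}e_n\dd\mu^n\ge-\frac d2p_n\log(C/p_n)$, where $p_n=\mu^n(B_r^c)$. Altogether,
\[
0\le\int_{B_r}H(m^n_x\mid k_x^n)\dd\mu^n\le\int e_n\dd\mu^n+\frac12\int\log\det a\dd\mu_t+\epsilon(r)+o(1),
\]
where $\epsilon(r)\to0$ as $r\to\infty$.

With \eqref{eq:en}, this gives the lower bound matching Proposition~\ref{prop:upper}. That proposition then shows that the right-hand side is at most $\epsilon(r)+o(1)$. By Pinsker's inequality, letting $n\to\infty$ and then $r\to\infty$, we get $\widehat m^n\to\Gamma_t$ in total variation. By \eqref{eq:second} the second moments in $\xi$ converge too, so the convergence holds in $\|\cdot\|_{\rm w}$.
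\end{proof}

\subsection{Proof of Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)--(v)]
Part (iv) is contained in Proposition~\ref{prop:onestep}.

\emph{Uniqueness.} On $[t_*,T]\times\R^d$, the field $a$ is continuous and positive definite. By the Stroock--Varadhan theorem and localization \cite[Theorem~7.2.1 and Section~10.1]{SV79}, the martingale problem for $\frac12a_t:D^2$ with a given law at time $t_*$ has at most one solution, and this solution is Markov. As $t_*>0$ is arbitrary and paths are continuous, a process as in (ii) is unique in law and Markov.

\emph{Tightness.} For the $n$-th partition $(t_k)$, write $h_k=t_{k+1}-t_k$, $X_k=M^n_{t_k}$, $\Delta_k=X_{k+1}-X_k$ and $\xi_k=\Delta_k/\sqrt{h_k}$. Proposition~\ref{prop:onestep} holds along arbitrary sequences, and $t\mapsto\Gamma_t$ is continuous. So, for each $t_*>0$,
\begin{equation}\label{eq:uniform}
\max_{k:\,t_k\ge t_*}\|\operatorname{Law}(X_k,\xi_k)-\Gamma_{t_k}\|_{\rm w}\longrightarrow0 .
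\end{equation}
In particular, the variables $|\xi_k|^2$ with $t_k\ge t_*$ are uniformly integrable. For the earlier steps, $\sum_{t_k<t_*}\E|\Delta_k|^2\to\int|x|^2\dd(\mu_{t_*}-\mu_0)$, which tends to zero with $t_*$. Two facts follow. First,
\begin{equation}\label{eq:lind}
\sum_k\E\big[|\Delta_k|^2;\,|\Delta_k|>\theta\big]\longrightarrow0\qquad\text{for every }\theta>0 .
\end{equation}
Second, the predictable quadratic variations $t\mapsto\sum_{t_{k+1}\le t}h_k\E[|\xi_k|^2\mid X_k]$ are tight with continuous limit points. By \cite[VI.4.13 and VI.3.26]{JS03}, the step processes with values $X_k$ are then tight with continuous limit points. Doob's inequality for the submartingale $(|M^n_t-X_k|-\theta)_+$ gives
\[
\mathbb P\Big(\sup_{t_k\le t\le t_{k+1}}|M^n_t-X_k|>2\theta\Big)\le\theta^{-2}\,\E\big[|\Delta_k|^2;\,|\Delta_k|>\theta\big].
\]
By \eqref{eq:lind}, $M^n$ is tight as well and has the same limit points.

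\emph{Identification.} Let $X$ be a limit point. It has marginals $(\mu_t)$, and it is a martingale because $M^n$ is bounded in $L^2$. For $\ph\in C_c^\infty(\R^d)$, Taylor's formula, \eqref{eq:uniform} and \eqref{eq:lind} give
\[
\sum_{t_k\ge t_*}\E\Big|\E[\ph(X_{k+1})-\ph(X_k)\mid X_k]-\frac{h_k}2(a_{t_k}:D^2\ph)(X_k)\Big|\longrightarrow0 .
\]
The chain is Markov, and $a:D^2\ph$ is bounded and continuous on $[t_*,T]\times\R^d$. Hence $X$ solves the martingale problem on every $[t_*,T]$. This proves existence in (ii), and uniqueness then gives (iii).

\emph{Extremality.} Let $M$ be as in (v). Apply It\^o's formula to a countable $C^2$-dense family of test functions. It shows that $b(x)=\E[\Sigma_t\mid M_t=x]$ is admissible for a.e.\ $t$. By Lemma~\ref{lem:duality} with $\ph=u_t$,
\[
\E\log\det\big(\Sigma_t\,a_t(M_t)^{-1}\big)\le\E\big[\Sigma_t:D^2u_t(M_t)\big]-d\le0 .
\]
Equality forces $\Sigma_t=a_t(M_t)$ almost surely. If it holds for a.e.\ $t$, then $M$ has the law of $X$ by (ii).
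\end{proof}

\section{Examples}\label{sec:examples}

For $d=1$, testing \eqref{eq:adm} with mollified call payoffs gives $a_t(x)=2\,\partial_tC/\partial_{xx}C$, where $C(t,x)=\int(y-x)_+\dd\mu_t(y)$. This is Dupire's formula. For Gaussian marginals $N(0,A_t)$ with $\dot A_t$ continuous and positive definite, the solution is $u_t(x)=\frac12x\cdot\dot A_t^{-1}x$, so $a_t=\dot A_t$. We now describe two larger families.

\subsection{Stochastic Covariance Models}

Let $\mu_t$ be the law of $Y_t+\int_0^t\sigma_s\dd B_s$, where $(Y,\sigma)$ is independent of the Brownian motion $B$. Assume that $Y$ is a bounded centered continuous martingale with a bounded continuous covariance rate $\Xi$. Assume that $\sigma$ is continuous and adapted, with $\sigma\sigma^\top$ bounded and uniformly positive definite. The case $\sigma=I$ is a Gaussian regularization, in the spirit of \cite{PRS}.

Let $A_t=\int_0^t\sigma\sigma^\top$, and let $\gamma_A$ be the density of $N(0,A)$. Then
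\[
\rho_t(x)=\E\,\gamma_{A_t}(x-Y_t),\qquad\dot\rho_t(x)=\tfrac12\E\big[(\sigma_t\sigma_t^\top+\Xi_t):D^2\gamma_{A_t}(x-Y_t)\big].
\]
These formulas give the regularity assumption. For $t\ge t_*$ and large $|x|$, they also give $g_t\asymp q_t\asymp|x|^2$ and $|\nabla V_t|\le C|x|$, so \eqref{eq:tails} holds. The conditional expectation of $\sigma_t\sigma_t^\top+\Xi_t$ given the position is admissible, continuous and positive definite. Lemma~\ref{lem:duality} then gives irreducibility, and Theorem~\ref{thm:main} applies.

\subsection{Self-Similar Marginals and Moment Maps}

Let $\mu_t$ be the law of $\sqrt t\,Y$, where $Y$ is centered and square integrable, with a positive $C^1$ density $e^{-V}$. Then $g_t=q_t/(2t)$ and $L_t(\ph)=\frac1{2t}\int x\cdot\nabla\ph\dd\mu_t$. Assumption~\ref{ass} holds as soon as $x\cdot\nabla V-d\ge\lambda(1+|\nabla V|)$ outside a ball. This covers Student laws with finite variance. It also covers every convex $V$, because then $x\cdot\nabla V\ge V(x)-\max_{\overline B_1}V+|\nabla V|$.

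Let $v$ be the convex function of \cite{CK15} whose gradient pushes $e^{-v}$ to the law of $Y$, and suppose that $\nabla v$ is a diffeomorphism of $\R^d$. Integration by parts shows that $t\,v^*(x/\sqrt t)$ solves \eqref{eq:AD}. Hence
\[
a_t(x)=D^2v\big(\nabla v^*(x/\sqrt t)\big),
\]
which is Fathi's Stein kernel \cite{Fa19}. Among all positive definite Stein kernels of $Y$, entropic martingale transport thus selects the one given by the moment map.

\subsection{Role of Irreducibility and of the Tails}

Given the other two assumptions, irreducibility is necessary and sufficient for the solvability of \eqref{eq:AD}. We do not know whether \eqref{eq:tails} can be removed when $d\ge2$. Its main role is to confine the contact points in Proposition~\ref{prop:bounds} to a fixed ball. Marginals carried by a proper subset of $\R^d$, such as lognormal laws or the compactly supported laws of \cite{BLS}, are not covered by Theorem~\ref{thm:main}. The proof also gives no rate of convergence in the mesh.

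\end{document}
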